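# Unbounded energy dissipation in Navier–Stokes flows with inflow and outflow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional Navier–Stokes equations in a smooth bounded domain, driven only by a prescribed boundary velocity. If this velocity is tangential, the mean energy dissipation is known to obey the Kolmogorov bound, which is uniform in the Reynolds number. We show that the bound is false for general boundary data. For a class of fixed, smooth, axisymmetric data with inflow and outflow, every steady axisymmetric solution dissipates at a rate of at least $c\log\log\mathrm{Re}$, and its kinetic energy and maximal speed diverge as well. The simplest example is the unit ball with a linear boundary velocity. The proof localizes the flux of angular momentum at a suitable distance from the wall and controls the backflow there by a topological argument. No assumption is made on the structure of the boundary layer.

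## 1 Introduction

We consider an incompressible fluid in a smooth bounded domain $\Omega\subset\mathbb R^3$, set in motion through its boundary. In dimensionless form the equations are

$$
\partial_t u+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \nabla\cdot u=0\quad\text{in }\Omega,\qquad u=a\quad\text{on }\partial\Omega, \tag{1.1}
$$

where $\nu=1/\mathrm{Re}$ is the inverse Reynolds number. The boundary velocity $a$ is smooth, does not depend on $t$ or $\nu$, and satisfies $\int_{\partial\Omega}a\cdot n=0$, with $n$ the outer normal.

The quantity of interest is the mean energy dissipation

$$
\varepsilon=\limsup_{t\to\infty}\frac1t\int_0^t\nu\|\nabla u\|_{L^2(\Omega)}^2\,dt'. \tag{1.2}
$$

In Kolmogorov's picture of turbulence, $\varepsilon$ is set by the imposed velocity and length scales alone. In the present units the corresponding upper bound is

$$
\varepsilon\le C(\Omega,a)\qquad\text{for all }0<\nu\le1. \tag{1.3}
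$$

Doering & Constantin (1992) proved (1.3) for plane shear flow by the *background method*, and Wang (1997) extended it to general domains with tangential data, $a\cdot n=0$. Doering, Spiegel & Worthing (2000) showed that it persists in a plane layer with uniform injection and suction. These bounds hold for all solutions, laminar or turbulent.

Much less is known when fluid crosses the boundary of a general domain. If $\partial\Omega$ is connected, the construction of Hopf (1941) gives

$$
\varepsilon\le Ce^{C\,\mathrm{Re}} .
$$

The difficulty is that a background flow carrying the prescribed flux must in general have strain away from the walls. The resulting limitations of the method are discussed by Gallet, Doering & Spiegel (2010) and Kumar (2022a). A related problem is unresolved for rough channels, where the bound proposed by Kerswell (2016) was withdrawn in a corrigendum.

There is nevertheless evidence in favour of (1.3). Yang, Martinez, Mazzucato & Vasseur (2024) considered general domains with inflow and outflow on separate boundary components. They proved that the dissipation stays bounded as $\nu\to0$ on any finite time interval on which the Euler equations have a classical solution. One is thus led to ask whether (1.3) holds for all smooth domains and all smooth data. In this paper we show that it does not.

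Let $(r,\theta,z)$ be cylindrical coordinates. We assume that $\Omega$ is obtained by rotating about the $z$-axis a plane domain $D\subset\{r>0\}$, bounded by a segment of the axis and by an arc $\Sigma$. We parametrize $\Sigma$ by arclength $s\in[0,s_*]$, starting from the upper pole. For axisymmetric data we set

$$
\Phi(s)=\int_0^s r\,a\cdot n\,ds',
$$

so that $2\pi\Phi(s)$ is the outward flux through the polar cap of radius $s$. Our hypotheses are the following.

* **(H1)** Fluid leaves through the upper pole: $W:=(a\cdot n)(0)>0$.
* **(H2)** There is $s_0\in(0,s_*)$ such that $\Phi>0$ on $(0,s_0)$ and $\Phi\le0$ on $[s_0,s_*]$.
* **(H3)** The data have swirl at $s_0$: $\gamma:=|ra_\theta|(s_0)>0$.

For every $\nu>0$, problem (1.1) with smooth axisymmetric data has a steady axisymmetric weak solution (Leray 1933; Korobkov, Pileckas & Russo 2015), and every steady weak solution is smooth up to the boundary (Galdi 2011). Our result is the following.

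**Theorem 1.** *Assume (H1)–(H3). There exist $c,\nu_0>0$, depending only on $\Omega$ and $a$, such that for $0<\nu<\nu_0$ every steady axisymmetric solution of (1.1) satisfies*

$$
\varepsilon\ \ge\ \frac{W\gamma^2}{200}\,\log\log\mathrm{Re} \tag{1.4}
$$

*and*

$$
\|u\|_{L^2(\Omega)}^2\ge c\log\log\mathrm{Re},\qquad \|u\|_{L^\infty(\Omega)}\ge c\,(\log\mathrm{Re})^{\frac1{24}}. \tag{1.5}
$$

*In particular, the bound (1.3) fails.*

As an example, let $\Omega$ be the unit ball and let $a$ be the sum of a uniform strain and a rigid rotation,

$$
a(\mathbf x)=\lambda\,(-x_1,-x_2,2x_3)+\sigma\,(-x_2,x_1,0),\qquad \lambda>0,\quad\sigma\neq0. \tag{1.6}
$$

Then $\Phi(s)=\lambda\sin^2s\cos s$, and the hypotheses hold with $s_0=\pi/2$, $W=2\lambda$ and $\gamma=|\sigma|$. Hence

$$
\varepsilon\ge\frac{\lambda\sigma^2}{100}\log\log\mathrm{Re}.
$$

If $\lambda=0$ or $\sigma=0$, the linear field itself solves (1.1), with $\varepsilon=O(\nu)$. Since $\lambda$ may be arbitrarily small, the bound for tangential data is destroyed by arbitrarily small analytic perturbations. The hypotheses also allow $a$ to vanish on most of $\partial\Omega$, as in a vortex chamber with fixed no-slip walls, an equatorial inlet and two axial outlets.

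To our knowledge, these are the first examples of fixed smooth Dirichlet data on a smooth domain for which the dissipation is proved to diverge. By (1.5), the solutions have no inviscid limit in $L^2$, even weakly or along a subsequence. Moreover, the maximum modulus estimate for steady flows (see Maz'ya & Rossmann 2009) cannot be made uniform in the viscosity.

The mechanism is the one familiar from the vortex of Burgers (1948). Fluid entering near $s_0$ carries angular momentum $\gamma$ and has to leave close to the axis, where its azimuthal speed would be $\gamma/r$. The flux of kinetic energy that is then destroyed at the outflow boundary behaves like $\int dr/r$. The difficulty is to exclude that the fluid gives up its angular momentum earlier. Eddies near the wall could remove it, and no a-priori description of the flow is available.

We deal with this in two steps. The first is a localization principle: a conserved flux can be evaluated at any distance from the wall. This principle was used to derive upper bounds by Otto & Seis (2011), Seis (2015) and Bleitner & Nobili (2024). We apply it to individual stream tubes in order to derive a lower bound, and choose a distance $\delta$ at which the dissipation is logarithmically small. The tubes are selected by first integrals of the flow, a standard class of test functions for problems with large drift (Berestycki, Hamel & Nadirashvili 2005).

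The second step is the construction of a cutoff function, constant along streamlines, which equals one on the wall and removes almost all of the backflow at distance $\delta$. It rests on the fact that streamlines in the meridian plane cannot cross. Kumar (2022b) argued, on the basis of the branching flows of Tobasco & Doering (2017), that planar topology obstructs steady transport to a wall. The cutoff provides a quantitative obstruction of this kind.

### Organization and notations

Section 2 contains the balance laws and a-priori estimates. In Section 3 we construct the cutoff (Lemma 4), localize the flux (Lemma 5) and prove Theorem 1. Section 4 discusses the interpretation and the limits of the result.

From now on $u$ is a steady axisymmetric solution, so that $\varepsilon=\nu\|\nabla u\|_{L^2(\Omega)}^2$. After a reflection we may assume $a_\theta(s_0)>0$. We write $A\lesssim B$ if $A\le CB$ with $C=C(\Omega,a)$, and we always take $\nu$ small depending on $\Omega$ and $a$. We set

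$$
L=\log\frac1\nu,\qquad K=1+\varepsilon,\qquad \eta=K^{\frac12}L^{-\frac18}.
$$

The symbol $\nabla u$ denotes the full three-dimensional gradient. On scalar functions of $(r,z)$, the operators $\nabla$, $\Delta$ and $\nabla^\perp=(-\partial_z,\partial_r)$ are the planar ones. Integrals over subsets of $D$ are taken with respect to $dr\,dz$.

## 2 Identities and a-priori bounds

Let $\psi$ be the Stokes stream function, defined by $\nabla^\perp\psi=(ru_r,ru_z)$ and $\psi=0$ on the axis. Then $\psi=\Phi$ on $\Sigma$. By the azimuthal component of (1.1), the angular momentum $\Gamma=ru_\theta$ solves

$$
u_r\partial_r\Gamma+u_z\partial_z\Gamma=\nu\Big(\partial_r^2\Gamma-\frac1r\partial_r\Gamma+\partial_z^2\Gamma\Big)\qquad\text{in }D.
$$

Since $\Gamma=0$ on the axis and $\Gamma=ra_\theta$ on $\Sigma$, the maximum principle gives

$$
|\Gamma|\lesssim1. \tag{2.1}
$$

To put the equation in divergence form, we define

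$$
\Psi=\psi-2\nu z,\qquad v=\nabla^\perp\Psi=(ru_r+2\nu,\ ru_z).
$$

Multiplication by $r$ then yields

$$
v\cdot\nabla\Gamma=\nu\,\nabla\cdot(r\nabla\Gamma),\qquad\nabla\cdot v=0\qquad\text{in }D. \tag{2.2}
$$

The first lemma bounds the derivatives of $\Gamma$ and $\Psi$ by the dissipation. The singular weight in (2.3) will produce the divergence in (1.4).

**Lemma 1 (Energy).** *The following estimates hold:*

$$
\nu\int_D\frac{|\nabla\Gamma|^2}{r}\le\frac\varepsilon\pi, \tag{2.3}
$$

$$
\nu\int_D\big(|\nabla\Gamma|^2+|\nabla\Psi|^2+|\nabla^2\Psi|^2\big)\lesssim K, \tag{2.4}
$$

$$
\int_{\{0<\Psi<1\}}|\nabla\Psi|^2\lesssim\Big(\frac K\nu\Big)^{\frac12}, \tag{2.5}
$$

$$
K\lesssim1+\|u\|_{L^2(\Omega)}^2. \tag{2.6}
$$

*Proof.* For an axisymmetric field,

$$
|\nabla u|^2=|\nabla u_r|^2+|\nabla u_\theta|^2+|\nabla u_z|^2+\frac{u_r^2+u_\theta^2}{r^2},\qquad\varepsilon=2\pi\nu\int_Dr|\nabla u|^2 .
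$$

Therefore $|\nabla\Gamma|^2\le2r^2|\nabla u_\theta|^2+2u_\theta^2\le2r^2|\nabla u|^2$. This proves (2.3), and with it the bound on $\nabla\Gamma$ in (2.4).

Next, $|\nabla\Psi|+|\nabla^2\Psi|\lesssim\nu+|u|+r|\nabla u|$. By the inequalities of Hölder and Sobolev and the boundary condition,

$$
\int_D|u|^2\le\Big(\int_Dr|u|^6\Big)^{\frac13}\Big(\int_Dr^{-\frac12}\Big)^{\frac23}\lesssim1+\|\nabla u\|_{L^2(\Omega)}^2\le\frac K\nu .
$$

This completes (2.4).

For (2.5), let $m=\min\{\Psi_+,1\}$. On $\partial D$ we have $|\nabla\Psi|\le r|u|+2\nu\lesssim1$. Hence

$$
\int_{\{0<\Psi<1\}}|\nabla\Psi|^2=\int_D\nabla m\cdot\nabla\Psi=\int_{\partial D}m\,\partial_n\Psi-\int_Dm\,\Delta\Psi\lesssim\Big(\frac K\nu\Big)^{\frac12}.
$$

Finally, let $A$ be a fixed smooth solenoidal extension of $a$. Testing (1.1) with $w=u-A$ gives

$$
\nu\|\nabla w\|_{L^2(\Omega)}^2=-\nu\int_\Omega\nabla A:\nabla w-\int_\Omega(u\cdot\nabla A)\cdot w, \tag{2.7}
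$$

and (2.6) follows from Young's inequality. ∎

The next identity is the balance law for functions of $\Gamma$ along stream tubes. It will allow us to move a flux from the wall into the fluid.

**Lemma 2 (Balance along stream tubes).** *Let $U\subset D$ be a Lipschitz domain and let $\zeta$ be a Lipschitz function on $\overline U$ with $v\cdot\nabla\zeta=0$ a.e. Let $\beta\in C^1(\mathbb R)$ be piecewise quadratic, and set $F_\beta=\beta(\Gamma)v-\nu r\beta'(\Gamma)\nabla\Gamma$. Then*

$$
\nu\int_U\zeta\,r\,\beta''(\Gamma)|\nabla\Gamma|^2=-\int_{\partial U}\zeta\,F_\beta\cdot n-\nu\int_Ur\,\beta'(\Gamma)\nabla\Gamma\cdot\nabla\zeta. \tag{2.8}
$$

*Proof.* The field $F_\beta$ is Lipschitz, and by (2.2) its divergence equals $-\nu r\beta''(\Gamma)|\nabla\Gamma|^2$ a.e. Multiply by $\zeta$ and integrate by parts. ∎

Near the upper pole we use coordinates $(s,y)$, where $y$ is the distance from $\Sigma$ and $s$ is the arclength parameter of the nearest point of $\Sigma$. These coordinates are smooth and nondegenerate up to the axis $\{s=0\}$. By smoothness and rotational symmetry,

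$$
r(s,y)=s\big(1+O(s+y)\big),\qquad\partial_sz(s,0)=O(s),\qquad\Phi'(s)=Ws\big(1+O(s)\big).
$$

We can therefore fix $\ell\in(0,s_0)$ such that the coordinates are valid on $[0,\ell]^2$ and, on this square,

$$
\Phi'(s)\ge\frac{Ws}2,\qquad|\Gamma(s,0)|\le\frac\gamma4,\qquad W\,r(s,y)^2\le3\Phi(s). \tag{2.9}
$$

By (H2), a point $s\ge\ell$ at which $\Phi$ is positive and small must be close to $s_0$. Using (H3), we fix $q_0\in(0,1)$ such that

$$
\Phi(\ell)>2q_0,\qquad\text{and}\qquad\Gamma\ge\frac{3\gamma}4\ \text{ on }\ \Sigma\cap\{s\ge\ell,\ 0<\Phi<2q_0\}. \tag{2.10}
$$

Both $\ell$ and $q_0$ depend only on $\Omega$ and $a$.

We now select the distance at which the flux will be evaluated. The gain of a factor $L$ in (2.11) is the source of smallness in the proof.

**Lemma 3 (Choice of the layer).** *Suppose $K\le L$. There exists $\delta\in[\nu,\nu^{4/5}]$ such that*

$$
\int_0^\ell\big(|\partial_s^2\Psi|^2+|\nabla\Gamma|^2\big)(s,\delta)\,ds\lesssim\frac K{L\nu\delta}. \tag{2.11}
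$$

*Moreover, $\Psi(\cdot,0)$ is strictly increasing on $[0,\ell]$, and*

$$
|\Psi-\Phi|\le\frac1{3L}\qquad\text{on }\Sigma\text{ and on }R:=[0,\ell]\times[0,\delta]. \tag{2.12}
$$

*Proof.* Let $e(y)$ denote the left-hand side of (2.11) at height $y$. By (2.4), $\int_0^\ell e(y)\,dy\lesssim K/\nu$. Since $\int_\nu^{\nu^{4/5}}dy/y=L/5$, there is $\delta\in[\nu,\nu^{4/5}]$ with $\delta e(\delta)\lesssim K/(L\nu)$.

By (2.9), $\partial_s\Psi(s,0)\ge(W/2-C\nu)s>0$ for $0<s\le\ell$. On $\Sigma$ we have $|\Psi-\Phi|\lesssim\nu$. On $R$, the embedding $H^1(D)\subset L^8(D)$, Morrey's inequality and (2.4) give

$$
|\Psi(s,y)-\Psi(s,0)|\lesssim\delta^{\frac34}\Big(\frac K\nu\Big)^{\frac12}\le\nu^{\frac1{10}}L^{\frac12}.
$$

This proves (2.12) for small $\nu$. ∎

## 3 Proof of Theorem 1

The flux of $v$ through the curve $\{y=\delta\}$, in the direction of the wall, is $\partial_s\Psi\,ds$. On the wall this flux is positive, but at distance $\delta$ it may change sign many times. The following lemma discards the part of the flow that turns back before reaching the wall. It concerns an arbitrary function on a rectangle, and its derivatives and integrals refer to the flat variables $(s,y)$.

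**Lemma 4 (Cutoff along streamlines).** *Let $f\in C^2(R)$, where $R=[0,\ell]\times[0,\delta]$. Suppose that $f(\cdot,0)$ is increasing and $f(0,\delta)<f(\ell,\delta)$. For every $h>0$ there is a Lipschitz function $\chi:R\to[0,1]$ such that*

$$
\chi(\cdot,0)=1,\qquad\partial_sf\,\partial_y\chi-\partial_yf\,\partial_s\chi=0\quad\text{a.e.}, \tag{3.1}
$$

$$
\int_R|\nabla\chi|^2\le\frac4h\Big(\int_R|\Delta f|+\int_{\partial R}|\nabla f|\Big), \tag{3.2}
$$

$$
\int_0^\ell\big[\chi\,(\partial_sf)_-^2\big](s,\delta)\,ds\le2h\int_0^\ell|\partial_s^2f(s,\delta)|\,ds. \tag{3.3}
$$

*Proof.* For $P\in R$ define

$$
\underline f(P)=\sup_{\mathcal C}\min_{\mathcal C}f,\qquad\overline f(P)=\inf_{\mathcal C}\max_{\mathcal C}f,
$$

where $\mathcal C$ ranges over the continuous paths in $R$ from $P$ to the side $\{y=0\}$. Such envelopes are known in image analysis as grayscale reconstructions (Vincent 1993). Clearly $\underline f\le f\le\overline f$, with equality on $\{y=0\}$.

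Joining the segment $[P',P]$ to a path starting from $P$, we see that

$$
\underline f(P')\ge\min\Big\{\underline f(P),\ \min_{[P,P']}f\Big\}. \tag{3.4}
$$

Since $f(P)\ge\underline f(P)$, the right-hand side is at least $\underline f(P)-\|\nabla f\|_{L^\infty}|P-P'|$. Thus $\underline f$ is Lipschitz. If $\underline f<f$ at some point, then $\min f>\max\underline f$ on a small convex neighbourhood of that point, and (3.4) shows that $\underline f$ is constant there. In the same way, $\overline f$ is Lipschitz and locally constant on $\{\overline f>f\}$.

We set

$$
m_1=\min\{f-\underline f,\,h\},\qquad m_2=\min\{\overline f-f,\,h\},\qquad\chi=\Big(1-\frac{m_1}h\Big)\Big(1-\frac{m_2}h\Big).
$$

Almost everywhere, $\nabla m_1\in\{0,\nabla f\}$ and $\nabla m_2\in\{0,-\nabla f\}$. This gives (3.1).

*Argument for (3.2).* For $i=1,2$, integration by parts and $0\le m_i\le h$ yield

$$
\int_R|\nabla m_i|^2=\Big|\int_R\nabla m_i\cdot\nabla f\Big|\le h\Big(\int_R|\Delta f|+\int_{\partial R}|\nabla f|\Big).
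$$

It remains to use $|\nabla\chi|^2\le2h^{-2}(|\nabla m_1|^2+|\nabla m_2|^2)$.

*Argument for (3.3).* Let $P_i=(s_i,\delta)$, with $s_1<s_2$ and $\chi(P_1),\chi(P_2)>0$. We claim that

$$
f(P_1)-f(P_2)<2h. \tag{3.5}
$$

Since $m_1(P_1)<h$, there is a path from $P_1$ to a point $(b_1,0)$ along which $f>f(P_1)-h$. Since $m_2(P_2)<h$, there is a path from $P_2$ to a point $(b_2,0)$ along which $f<f(P_2)+h$. If $b_1\le b_2$, then (3.5) follows from $f(b_1,0)\le f(b_2,0)$. If $b_1>b_2$, the endpoints of the two paths alternate along $\partial R$. The paths then intersect, and (3.5) follows by evaluating $f$ at a common point.

Now let $I$ be a connected component of $\{s\in[0,\ell]:\partial_sf(s,\delta)<0\}$. The function $f(\cdot,\delta)$ is strictly decreasing on $I$. By (3.5), it maps $I\cap\{\chi(\cdot,\delta)>0\}$ into an interval of length $2h$. Hence, on $\{y=\delta\}$,

$$
\int_I\chi\,|\partial_sf|\,ds\le2h .
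$$

Because $f(0,\delta)<f(\ell,\delta)$, we have $I\ne[0,\ell]$. So $\partial_sf$ vanishes at an endpoint of $I$, and

$$
\sup_I|\partial_sf|\le\int_I|\partial_s^2f|\,ds.
$$

Multiplying the last two inequalities and summing over $I$ proves (3.3). ∎

We combine this cutoff with Lemma 2. The resulting estimate says that each stream tube leaving near the pole must dissipate angular momentum inside the layer $R$.

**Lemma 5 (Localization).** *Suppose $K\le L$, and let $\delta$ and $R$ be as in Lemma 3. If $L^{-1}\le q$ and $8q\le q_1\le q_0$, then*

$$
\frac{\gamma^2}{16}\log\frac{q_1}{4q}\le\nu\int_{E}\frac r\Psi|\nabla\Gamma|^2+C\frac\eta q,\qquad E=R\cap\{q<\Psi<q_1\}\cap\Big\{\Gamma>\frac\gamma4\Big\}. \tag{3.6}
$$

*Moreover,*

$$
Wr^2\le4\Psi\qquad\text{on }E. \tag{3.7}
$$

*Proof.* On $E$, the bounds (2.9) and (2.12) give $Wr^2\le3\Phi\le3\Psi+q\le4\Psi$, which is (3.7). We prove (3.6) in four steps.

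*Step 1: the cutoff.* By Lemma 3 and (2.10), the function $f=\Psi(s,y)$ satisfies the assumptions of Lemma 4. On the side $\{y=0\}$ we have $|\nabla f|\lesssim1$. We estimate the integral of $|\nabla f|$ over the side $\{y=\delta\}$ by integrating in $y$ from the wall, and those over the lateral sides by averaging in $s$. Together with (2.4) and $\delta\ge\nu$, this gives

$$
\int_R|\Delta f|+\int_{\partial R}|\nabla f|\lesssim1+\int_R\big(|\nabla f|+|\nabla^2f|\big)\lesssim\Big(\frac{\delta K}\nu\Big)^{\frac12}.
$$

Let $\chi$ be the cutoff corresponding to

$$
h=(\nu\delta K)^{\frac12}L^{\frac14}.
$$

The vanishing of the Jacobian in (3.1) does not depend on the coordinates, so $v\cdot\nabla\chi=0$ a.e. From (3.2) we obtain

$$
\nu\int_R|\nabla\chi|^2\lesssim L^{-\frac14}. \tag{3.8}
$$

From (3.3), (2.11) and the Cauchy–Schwarz inequality we obtain

$$
\int_0^\ell\big[\chi\,(\partial_s\Psi)_-\big](s,\delta)\,ds\lesssim h^{\frac12}\Big(\frac K{L\nu\delta}\Big)^{\frac14}=\eta. \tag{3.9}
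$$

*Step 2: the stream tubes.* Define

$$
g(t)=\min\Big\{\frac{t-q}{q^2},\ \frac1t,\ \frac{q_1-t}{q^2}\Big\}\quad\text{for }q<t<q_1,\qquad g(t)=0\quad\text{otherwise}.
$$

Then $0\le g\le q^{-1}$ and $|g'|\le q^{-2}$. Since $g(t)=1/t$ on $[2q,q_1/2]$,

$$
\int_{\mathbb R}g\ge\log\frac{q_1}{4q}. \tag{3.10}
$$

The function $g(\Psi)$ vanishes on the axis, where $|\Psi|\lesssim\nu$. By (2.10) and (2.12), it also vanishes on the side $\{s=\ell\}$ of $R$.

On the side $\{y=\delta\}$ we introduce the signed measure

$$
d\mu=g(\Psi)\,\chi\,\partial_s\Psi\,ds .
$$

By (3.9), its negative part has mass at most $C\eta/q$.

Three viscous errors will occur, and they obey the same bound. By (2.11) and $\delta\ge\nu$,

$$
\nu\int_0^\ell\big[g(\Psi)|\nabla\Gamma|\big](s,\delta)\,ds\lesssim\frac1q\Big(\frac{\nu K}{\delta L}\Big)^{\frac12}\le\frac\eta q. \tag{3.11}
$$

By (2.4) and (3.8),

$$
\nu\int_Rg(\Psi)|\nabla\Gamma||\nabla\chi|\lesssim\frac\eta q. \tag{3.12}
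$$

By (2.4), (2.5), $q^{-1}\le L$ and $K\le L$,

$$
\nu\int_D|\nabla\Gamma||\nabla g(\Psi)|\lesssim\frac{K^{\frac34}\nu^{\frac14}}{q^2}\le\frac{K^{\frac12}L^{\frac54}\nu^{\frac14}}q\lesssim\frac\eta q. \tag{3.13}
$$

*Step 3: the fluxes.* Let $\Sigma_0=\Sigma\cap\{s\le\ell\}$ and

$$
\beta_1(t)=\frac12\Big(\frac{3\gamma}4-t\Big)_+^2,\qquad\beta_2(t)=\frac12\Big(t-\frac\gamma4\Big)_+^2 .
$$

We apply (2.8) with $U=R$ and $\zeta=g(\Psi)\chi$. The lateral sides do not contribute, and $\chi=1$ on $\Sigma_0$. For $\beta\equiv1$ there are no viscous terms, and we find

$$
\int d\mu=\int_0^\ell\big[g(\Psi)\partial_s\Psi\big](s,0)\,ds=\int_{\mathbb R}g. \tag{3.14}
$$

For $\beta=\beta_i$, using (2.1) and (3.11)–(3.13), we find

$$
\nu\int_Rg(\Psi)\chi\,r\,\beta_i''(\Gamma)|\nabla\Gamma|^2=\int\beta_i(\Gamma)\,d\mu-\int_{\Sigma_0}g(\Psi)F_{\beta_i}\cdot n+O\Big(\frac\eta q\Big). \tag{3.15}
$$

By (2.9), $F_{\beta_2}=0$ on $\Sigma_0$. Since $\chi\le1$ and $g(t)\le1/t$ for $t>0$, it follows that

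$$
\int\beta_2(\Gamma)\,d\mu\le\nu\int_E\frac r\Psi|\nabla\Gamma|^2+C\frac\eta q. \tag{3.16}
$$

Next we apply (2.8) with $U=D$, $\zeta=g(\Psi)$ and $\beta=\beta_1$. At a point of $\Sigma\setminus\Sigma_0$ where $g(\Psi)\neq0$, we have $0<\Phi<2q_0$ by (2.12). Hence $F_{\beta_1}=0$ there, by (2.10). Using (3.13), we obtain

$$
\nu\int_Dg(\Psi)\,r\,\beta_1''(\Gamma)|\nabla\Gamma|^2=-\int_{\Sigma_0}g(\Psi)F_{\beta_1}\cdot n+O\Big(\frac\eta q\Big). \tag{3.17}
$$

The left-hand side of (3.17) is at least as large as that of (3.15) with $i=1$, and the two wall terms coincide. Subtracting, we conclude that

$$
\int\beta_1(\Gamma)\,d\mu\le C\frac\eta q. \tag{3.18}
$$

*Step 4: conclusion.* We have $\beta_1+\beta_2\ge\gamma^2/16$ on $\mathbb R$. Thus $\beta_1(\Gamma)+\beta_2(\Gamma)-\gamma^2/16$ is nonnegative, and it is bounded by (2.1). Since the negative part of $\mu$ has mass at most $C\eta/q$,

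$$
\int\big(\beta_1(\Gamma)+\beta_2(\Gamma)\big)\,d\mu\ge\frac{\gamma^2}{16}\int d\mu-C\frac\eta q .
$$

Inserting (3.10), (3.14), (3.16) and (3.18) proves (3.6). ∎

### 3.1 Dissipation and kinetic energy

Suppose that (1.4) fails, that is,

$$
\varepsilon<\frac{W\gamma^2}{200}\log L .
$$

Then $K\lesssim\log L$, and in particular $K\le L$. We apply Lemma 5 with $q_1=q_0$ and $q=L^{-1/8}$, so that $\eta/q=K^{1/2}$. By (3.7) and (2.3),

$$
\nu\int_E\frac r\Psi|\nabla\Gamma|^2\le\frac{4\nu}W\int_D\frac{|\nabla\Gamma|^2}r\le\frac{4\varepsilon}{\pi W}.
$$

Therefore (3.6) yields

$$
\frac{\gamma^2}{128}\log L\le\frac{4\varepsilon}{\pi W}+CK^{\frac12}\le\frac{\gamma^2}{50\pi}\log L+C(\log L)^{\frac12}.
$$

As $50\pi>128$, this is impossible for small $\nu$. This proves (1.4). The first bound in (1.5) now follows from (2.6).

### 3.2 Maximal speed

Let $M=\|u\|_{L^\infty(\Omega)}$. Then $M\ge W$, and $K\lesssim M^2$ by (2.6). We may assume $M\le L^{1/24}$, so that $K\le L$. We choose

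$$
q_1=8q=\frac1{M^2}\min\Big\{\frac{W\gamma^2}{64},\ q_0W^2\Big\},
$$

which is admissible in Lemma 5 for small $\nu$. At a point of $E$, the bound (3.7) would give

$$
\Gamma^2\le M^2r^2\le\frac{4M^2q_1}W\le\frac{\gamma^2}{16},
$$

contrary to the definition of $E$. Thus $E$ is empty, and (3.6) reduces to

$$
1\lesssim\frac\eta q\lesssim M^3L^{-\frac18}.
$$

This is the second bound in (1.5), and Theorem 1 is proved. ∎

## 4 Conclusion

Theorem 1 shows that the restriction to special data in the known proofs of the Kolmogorov bound is not only a limitation of the background method. No estimate valid for all solutions of (1.1) can give (1.3) for the data (1.6). The argument behind (1.3) assumes that the boundary velocity sets the velocity scale of the flow. When fluid crosses the boundary, the pressure does work there, and by (1.5) the interior speeds can become arbitrarily large compared with the imposed ones.

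Through-flow and swirl alone do not cause the divergence. Suppose that $a$ is a constant vector plus a tangential field. Then $a$ has a bounded solenoidal extension $A$ which is constant outside a boundary layer of thickness $d$ and satisfies $|\nabla A|\lesssim d^{-1}$. As in Wang (1997), identity (2.7) and Poincaré's inequality in the layer give

$$
\nu\|\nabla w\|_{L^2}^2\lesssim d\,\|\nabla w\|_{L^2}^2+\big(\nu d^{-\frac12}+d^{\frac12}\big)\|\nabla w\|_{L^2}.
$$

Choosing $d$ to be a small multiple of $\nu$ yields $\varepsilon\lesssim1$. What matters in Theorem 1 is that fluid with nonzero angular momentum enters at the same value of the stream function as the axis.

We do not expect the rate in (1.4) to be optimal. A laminar suction layer beneath the vortex $\gamma/r$ dissipates $W\gamma^2/(2r^2)$ per unit area (Doering, Spiegel & Worthing 2000). Integrating down to the Burgers radius $\nu^{1/2}$ suggests $\varepsilon\approx\frac\pi2W\gamma^2\log\mathrm{Re}$. This is only a formal calculation. Our proof follows the angular momentum down to radii of order $(\log\mathrm{Re})^{-1/16}$, which accounts for the second logarithm. It uses only incompressibility and the azimuthal equation, so the meridional equations may give more.

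Finally, the solutions in Theorem 1 are steady and may well be unstable. They rule out a general bound, but they do not determine the dissipation of turbulent solutions with the same data. Our argument also leaves open whether (1.3) holds in two dimensions, and whether its analogue holds for flux-driven flow in periodic pipes with impermeable walls of general shape.
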